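\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\title{\textbf{The exponent of approximation by rational hypersurfaces in high dimension}}
\author{Claude}
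\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wirsing's problem on approximation by algebraic numbers was extended by Schmidt in 2007 to the approximation of points of $\R^n$ by rational hypersurfaces of degree at most $d$. The expected exponent is the number $N$ of monomials. We prove that, for $n$ large in terms of $d$, the best exponent valid for all points has order $N/\sqrt d$, up to a factor $(\log d)^2$. In particular, no fixed proportion of the expected exponent is always attained.
\end{abstract}

\section{Introduction}

A real number can be approximated by algebraic numbers of bounded degree, and a point of $\R^n$ by rational hyperplanes. In 2007, Schmidt \cite{Schmidt} brought the two subjects together by asking how close a point of $\R^n$ must be to hypersurfaces of bounded degree defined over $\Q$. An account of this problem is given in \cite[Section 3.5]{Wald}. We begin with the notation needed to state it.

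\bigskip

Let $\PP$ be the space of real polynomials in $n$ variables of degree at most $d$, and let $\PP_\Z$ be the lattice of those with integer coefficients. Its rank is $N=\binom{n+d}{d}$. The height $H(P)$ of $P\in\PP$ is the Euclidean norm of its vector of coefficients, and $Z(P)$ is the set of its real zeros. We write $\II(n,d)$ for the set of points of $\R^n$ at which no non-zero element of $\PP_\Z$ vanishes.

\begin{defi}
For $\alpha\in\II(n,d)$, the exponent $\omega_d(\alpha)$ is the supremum of the numbers $w$ for which
$$\dist(\alpha,Z(P))\le H(P)^{-w}$$
has infinitely many solutions $P\in\PP_\Z\setminus\{0\}$. We put $\omega(n,d)=\inf_{\alpha\in\II(n,d)}\omega_d(\alpha)$.
\end{defi}

The Borel--Cantelli lemma gives $\omega(n,d)\le N$. The box principle provides infinitely many $P$ with $|P(\alpha)|\ll H(P)^{1-N}$, and such a polynomial has a zero at distance $\ll H(P)^{-N}$ from $\alpha$ unless its gradient is abnormally small. The expected value of $\omega(n,d)$ is therefore $N$. This is Wirsing's conjecture when $n=1$, and Schmidt's question in general. Our result determines the order of $\omega(n,d)$ in high dimension, up to a logarithmic factor.

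\begin{theo}\label{main}
There are absolute constants $c,C>0$ such that, for every $d\ge2$ and every $n\ge n_0(d)$,
$$c\,\frac{N}{\sqrt d}\ \le\ \omega(n,d)\ \le\ C\,\frac{N(\log d)^2}{\sqrt d}.$$
The lower bound holds as soon as $n\ge d^2$. The upper bound remains true if $Z(P)$ is replaced by the set of complex zeros of $P$.
\end{theo}

For $n=1$, Wirsing \cite{Wirsing} proved that $\omega(1,d)\ge N/2$, and Davenport and Schmidt \cite{DS} that $\omega(1,2)=3$. For large $d$, the factor $1/2$ was raised to $1/\sqrt3$ by Badziahin and Schleischitz \cite{BS}, and to $1/(2-\log2)$ by Po\"els \cite{Poels}. Theorem~\ref{main} shows that in several variables even Wirsing's theorem fails, whatever absolute constant is put in place of $1/2$. Lower bounds in several variables are studied in \cite{Schmidt}, and related estimates, with constants depending on $n$, are due to Amoroso \cite{Amoroso} and Philippon \cite{Philippon}. For $n$ large compared with $d$, we know of no published upper bound smaller than $N$, and of no published lower bound of larger order than $N/d$, which follows at once from Lemma~\ref{derivative}. We do not determine the correct power of $\log d$, and the theorem says nothing about fixed $n$ and large $d$.

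\bigskip

The point $\alpha$ which gives the upper bound is constructed in Section~\ref{construction}. At each scale it is close to a union of conjugate linear subspaces, a variant of the star configurations of \cite{GHM}. The order of vanishing of a typical monomial along this union is the positive part of a centred binomial variable, and this is the origin of $\sqrt d$. The point is the sum of a lacunary series. As in Guillot's work on subspaces \cite{Guillot}, the terms of the series run cyclically through several positions, and we use the rational subspaces determined by a partial sum and the next few terms. Section~\ref{valuation} combines the orders of vanishing into a valuation. We show that few polynomials are lost when the valuation is raised (Lemma~\ref{count}), and that the valuation governs the size of a polynomial near $\alpha$ (Lemmas~\ref{nonvanishing} and~\ref{size}). The upper bound is deduced in Section~\ref{upper}.

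Section~\ref{lower} proves the lower bound and can be read on its own. If $\omega_d(\alpha)$ is small, then the set of polynomials which are small at $\alpha$ is almost invariant under signed permutations of the variables (Lemma~\ref{involution}). This allows us to halve their logarithmic height while keeping them small (Lemma~\ref{halving}), which cannot go on indefinitely.

\bigskip

The main difficulties lie in Lemmas~\ref{nonvanishing} and~\ref{halving}. The first relies on the non-divergence theorem of Kleinbock and Margulis, and the second on a submodularity argument for approximate groups.

\section{Construction of the point $\alpha$}\label{construction}

We fix $d\ge2$ and put
$$h=\lfloor d/2\rfloor,\qquad \ell=\lceil\log_2(10d)\rceil,\qquad \gamma=2+1/\ell,\qquad m=\ell d^3.$$
For large $n$, let
$$Q=\lceil3d\log n\rceil,\qquad r=\lceil(\log n)^2\rceil,\qquad L=\lceil(\log\log n)^2\rceil,\qquad R=L+\ell+1,$$
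and let $F$ be the least positive integer with $n'=r(2Fm)^R\ge n$. Then $\log F\sim(\log n)/R$, so that $n'\sim n$. Deleting coordinates of a point cannot increase its exponent. It is therefore enough to work in dimension $n'$, which we call $n$ from now on. As $n\to\infty$,
\begin{equation}\label{parameters}
N\gamma^{L-Q},\qquad Q/r,\qquad r^{d+7}(2/\gamma)^L,\qquad \gamma^L/F,\qquad (m!)^R\gamma^L/n\qquad\text{all tend to }0.
\end{equation}
The scales of the construction are
$$\delta_k=\gamma^k,\qquad b_k=\frac{\sqrt d}{20\ell}\,\delta_k,\qquad u_k=3C_0\ell N\delta_k,\qquad \Lambda_k=n\delta_k,$$
where $C_0\ge1$ is the absolute constant in \eqref{Sigma}. Polynomials of logarithmic height about $b_i$ will have no zero within $e^{-4u_i}$ of $\alpha$, and $\Lambda_i$ will bound the error terms. We have $\sum_{k<i}u_k\le u_i$ and $2du_{i-\ell}\le u_i/5$. For a finite set $S$ of integers we write $u(S)=\sum_{k\in S}u_k$.

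In Sections~\ref{construction} to~\ref{upper}, $n$ is large in terms of $d$, and the index $i$ is then taken large. Constants in $O(\cdot)$ depend only on $d$, constants in $\ll$ may depend on $n$ and $d$, and $o(\delta_i)$ refers to $i\to\infty$. By \eqref{parameters} and $N\ge n^2/2$, a quantity $O((m!)^R\delta_{i+L})$ is at most $\Lambda_i$, and a quantity $O(\Lambda_i)$ is at most $u_{i-\ell}/100$.

\bigskip

We use quantitative non-divergence in the following form. Relative versions of this kind appear in \cite[Section 5]{LMMS} and \cite{Saxce}.

\begin{lem}\label{KM}
Let $\Gamma$ be a free abelian group of finite rank. For $t\in\R^p$, let $\Phi_t$ be an injective linear map from $\Gamma\otimes\R$ to a Euclidean space, depending polynomially on $t$. For a rational subspace $W$, put
$$\VV(W)=\sup_{t\in[-1,1]^p}\covol\Phi_t(W\cap\Gamma),\qquad \VV(0)=1,$$
and let $W_*$ minimize $\VV$. For $0<\varepsilon<1$, the set of $t\in[-1,1]^p$ such that $\|\Phi_tP\|<\varepsilon$ for some $P\in\Gamma\setminus W_*$ has measure at most $c_1\varepsilon^{c_2}$. Here $c_1,c_2>0$ depend only on $p$, the rank of $\Gamma$ and the degree of $\Phi$.
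\end{lem}

\begin{proof}
If $W_*=0$, so that $\VV\ge1$, this is \cite[Theorem 5.2]{KM} applied to $(\Phi_t^\intercal\Phi_t)^{1/2}$. Indeed the squared covolumes are polynomials of bounded degree, hence good functions in the sense of that theorem (see \cite[Section 3]{BKM}).

In general, let $w_*$ be the exterior product of a basis of $W_*\cap\Gamma$, and consider
$$\Psi_tP=\VV(W_*)^{-1}\,\Phi_tw_*\wedge\Phi_tP$$
on $\Gamma/(W_*\cap\Gamma)$. If $W\supset W_*$ and $\dim W/W_*=j\ge1$, the covolume of $W/W_*$ under $\Psi_t$ is
$$\VV(W_*)^{-j}\,\|\Phi_tw_*\|^{j-1}\covol\Phi_t(W\cap\Gamma).$$
For polynomials of bounded degree on a cube, the supremum of a product is comparable to the product of the suprema. The supremum of this covolume is therefore bounded below by a positive constant, and the first case applies to a constant multiple of $\Psi_t$. Since $\|\Psi_tP\|\le\|\Phi_tP\|$ on the cube, the lemma follows.
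\end{proof}

For an $F\times F$ matrix $Y$, let
$$U(Y)=\begin{pmatrix}I_F&Y\\0&I_F\end{pmatrix},\qquad A_k=\begin{pmatrix}e^{\delta_k}I_F&0\\0&e^{-\delta_k}I_F\end{pmatrix}.$$
The matrices $Y$ will have entries in $[-1,1]$. Let $Y_1,Y_2,\ldots$ be independent and uniformly distributed among them.

\begin{lem}\label{matrices}
(i) In any fixed finite-dimensional representation of $\mathrm{SL}_{2F}(\R)$, we have $\sup_Y\|A_kU(Y)w\|\gg\|w\|$, uniformly in $k$ and $w$.

(ii) Almost surely, there are $s_k\in\mathrm{GL}_{2F}(\Z)$ of the form $s_k=g_kA_kU(Y_k)$ with $\log\|g_k^{\pm1}\|=o(\delta_k)$.
\end{lem}

\begin{proof}
Part (i) is an observation of Shah \cite{Shah}. If $w\ne0$, the span of the vectors $U(Y)w$ contains a non-zero vector fixed by every $U(Y)$. By the representation theory of $\mathrm{SL}_2$, such a vector lies in the sum of the eigenspaces of $A_k$ with eigenvalue at least $1$. If $\mathrm{pr}$ denotes the projection onto this sum, then $\sup_Y\|\mathrm{pr}\,U(Y)w\|$ is a norm in $w$, independent of $k$. This gives (i).

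Apply (i) to the exterior powers of $\R^{2F}$. By Lemma~\ref{KM} and Borel--Cantelli, almost surely the unimodular lattice $A_kU(Y_k)\Z^{2F}$ has first minimum at least $1/\delta_k$ for all large $k$. Take for $g_k^{-1}$ the matrix of a reduced basis. Then $\log\|g_k^{\pm1}\|\ll\log\delta_k$.
\end{proof}

To the index $i$ we attach the sets of integers
$$J_i^-=\{i-\ell,\ldots,i\},\qquad J_i^+=\{i+1,\ldots,i+L\},\qquad J_i=J_i^-\cup J_i^+.$$
Note that $J_i$ is a complete system of residues modulo $R$. For $i\ge i_0$ we shall choose a basis $\beta_{i,1},\ldots,\beta_{i,r}\in\Z^r$ of $\R^r$, with matrix $B_i$, and integers $z_i=(z_{i,p,a})_{1\le p\le d,\,1\le a\le r}$. With $\bar k=\ell\lfloor k/\ell\rfloor$, these data define recursively
\begin{gather*}
\Xi_k=\Span\{\zeta_{j,p,\pi}:\ j\ge i_0,\ \bar k-Q\le j<\bar k+\ell-L\}\subset\R^r,\\
\pi_i(a)=\{k\in J_i^-:\beta_{i,a}\notin\Xi_k\},\qquad
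\zeta_{i,p,\pi}=\sum_{a:\,\pi_i(a)=\pi}z_{i,p,a}\beta_{i,a},
\end{gather*}
where $\pi$ runs through the values of $\pi_i$. In particular,
\begin{equation}\label{inXi}
\zeta_{j,p,\pi}\in\Xi_k\qquad\text{if }k-Q\le j<k-L,\text{ or if }k\in J_j^-\setminus\pi.
\end{equation}

\begin{lem}\label{bases}
If $i_0$ is large, the choices can be made so that, for all $i\ge i_0$:
\begin{itemize}
\item[(i)] each $\Xi_k$ with $k\in J_i^-$ is spanned by some of the $\beta_{i,a}$, and $\pi_i$ takes at most four values;
\item[(ii)] no non-zero integer polynomial of degree at most $d$, with coefficients bounded by $\exp(2^Lr\delta_i)$, vanishes at $z_i$;
\item[(iii)] $\log\|B_i^{\pm1}\|\le\delta_i/r$, while $\log\|z_i\|$ and $\log\|\zeta_{i,p,\pi}\|$ are at most $r^{d+3}2^L\delta_i\le\delta_{i+L}$.
\end{itemize}
\end{lem}

\begin{proof}
We argue by induction on $i$. For $k\in J_i^-$ there are at most two subspaces $\Xi_k$. They are spanned by integer vectors already constructed, of norm at most $T=\exp(r^{d+3}2^L\delta_{i+\ell-L})$. Take an integer basis of their intersection by Cramer's rule, complete it in each of the two subspaces by some of these generators, and complete the result by unit vectors. This gives (i), with $\log\|B_i^{\pm1}\|\le r^3\log T\le\delta_i/r$ by \eqref{parameters}.

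The product of all the polynomials in (ii) has degree at most $T'=d(3\exp(2^Lr\delta_i))^{(dr+1)^d}$, so it is non-zero at some integer point $z_i\in[0,T']^{dr}$. The remaining bounds follow.
\end{proof}

These choices do not depend on the $Y_k$. We also note that $\dim\Xi_k\le4d(Q+\ell)$.

\bigskip

By Hilbert's irreducibility theorem there are totally real fields $K_k$ of degree $m$, indexed by $k\in\Z/R\Z$, whose normal closures generate a field $\K\subset\R$ with Galois group $\mathfrak S_m^R$. For $1\le\sigma\le m$, let $\theta_{k,\sigma}\in\K^m$ be the image of a fixed integral basis of $K_k$ under its $\sigma$-th embedding. We write
$$E=\bigotimes_{k\in\Z/R\Z}(\R^{2F}\otimes\R^m),\qquad \R^n=\R^r\otimes E=E^r,$$
and let $B_i$ act on $\R^n$ through the factor $\R^r$. Linear forms are identified with their vectors of coefficients.

At the index $i$, consider the families $\iota=(c_k,\sigma_k)_{k\in J_i}$ with $1\le c_k\le2F$ and $1\le\sigma_k\le m$. If $(\mathbf e_c)$ is the canonical basis of $\R^{2F}$, the formulas
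$$\lambda_\iota=\bigotimes_{k\in J_i}(s_k\mathbf e_{c_k}\otimes\theta_{k,\sigma_k}),\qquad y_{a,\iota}(x_1,\ldots,x_r)=\lambda_\iota(x_a)$$
define coordinates on $E$ and on $\R^n$. The changes of coordinates and their inverses have norm at most $e^{O(\delta_{i+L})}$. We put
$$S(\iota)=\{k\in J_i:\ c_k\le F,\ \sigma_k>h\},\qquad \nu(y_{a,\iota})=u(S(\iota)\cap\pi_i(a))\le2u_i,$$
and we introduce the box
$$\BB_i=\{x\in\R^n:\ |y_{a,\iota}(x)|\le e^{-\nu(y_{a,\iota})+\Lambda_i}\text{ for all }a,\iota\}.$$
For a family $t=(t_{p,\pi,\iota})$ of numbers in $[-1,1]$, let
\begin{equation}\label{tau}
\tau_{p,\pi,\iota}=t_{p,\pi,\iota}\exp\Big(-2u_{i-\ell}-u\big(S(\iota)\cap(\pi\cup J_i^+)\big)\Big),
\end{equation}
and let $D_i(t)\in\BB_i$ be the point with coordinates
\begin{equation}\label{substitution}
y_{a,\iota}=\sum_{p=1}^dz_{i,p,a}\,\tau_{p,\pi_i(a),\iota}.
\end{equation}
Thus $B_iD_i(t)=\sum_{p,\pi}\zeta_{i,p,\pi}\otimes\tau_{p,\pi}$, where $\tau_{p,\pi}\in E$ is defined by $\lambda_\iota(\tau_{p,\pi})=\tau_{p,\pi,\iota}$.

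Choose such a family $t_i$ for each $i$, and round each $\tau_{p,\pi}$ to a nearest point $\tau'_{p,\pi}$ whose standard coordinates have denominator $q_i=2^{\lceil6u_{i+L}\rceil}$. Starting from a large index $i_1$, we define
$$\xi_i=\sum_{p,\pi}\zeta_{i,p,\pi}\otimes\tau'_{p,\pi}\in q_i^{-1}\Z^n,\qquad \alpha=\sum_{i\ge i_1}\xi_i.$$
The exponential in \eqref{tau} is at least $e^{-3u_{i+L}}$, whereas $q_i\ge e^{4u_{i+L}}$. Hence the coordinates of $\tau'_{p,\pi}$ still have the form \eqref{tau}, with $|t_{p,\pi,\iota}|\le2$. In particular the series converges. Moreover,
\begin{equation}\label{rounding}
\|B_i^{-1}\xi_i-D_i(t_i)\|\le e^{-4u_i}.
\end{equation}

\begin{lem}\label{box}
For large $i$, the point $x_i^0=B_i^{-1}\sum_{j\ge i-Q,\ j\ne i}\xi_j$ lies in $\BB_i$.
\end{lem}

\begin{proof}
Fix a coordinate $y_{a,\iota}$ at the index $i$ and put $S=S(\iota)\cap\pi_i(a)$. Let $(\beta^*_{i,a})$ be the basis dual to $(\beta_{i,a})$. A summand of $\xi_j$ contributes $\beta_{i,a}^*(\zeta_{j,p,\pi})\,\lambda_\iota(\tau'_{p,\pi})$ to this coordinate. For $k\in S$, the form $\beta^*_{i,a}$ vanishes on $\Xi_k$, and $j\ge k-Q$. By \eqref{inXi}, the contribution is zero unless each $k\in S$ either lies in $\pi\cup J_j^+$ or is smaller than $j-\ell$.

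In that case, expand $\lambda_\iota$ in the coordinates attached to the index $j$. The tensor factors with $k\in J_i\cap J_j$ are unchanged. By \eqref{tau} and $\sum_{k<j-\ell}u_k\le u_{j-\ell}$, the contribution is at most
$$\exp\big(-u(S)-u_{j-\ell}+O(\delta_{i+L}+\delta_{j+L})\big)$$
in absolute value. It remains to sum over $j,p,\pi$.
\end{proof}

\section{Valuation of polynomials}\label{valuation}

In this section polynomials are expanded in the coordinates $y_{a,\iota}$ attached to the index $i$. For a monomial $\mm$ and $k\in J_i$, we count the factors $y_{a,\iota}$ of $\mm$, with multiplicity, in two ways:
\begin{itemize}
\item $f_k(\mm)$ is the number of factors with $c_k\le F$;
\item $\kappa_k^0(\mm)$ is the number of factors with $k\in S(\iota)\cap(\pi_i(a)\cup J_i^+)$.
\end{itemize}
The Galois group of $\K$ permutes the monomials, acting on the indices $\sigma_k$ independently for each $k$. Let $\kappa_k(\mm)$ be the least value of $\kappa_k^0$ on the conjugates of $\mm$. A single conjugate attains all these minima. We have
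\begin{equation}\label{kappa}
\kappa_k(\mm)\le(f_k(\mm)-h)_+,
\end{equation}
with equality if the factors have distinct indices $\sigma_k$ and all satisfy $k\in\pi_i(a)$. The same definitions apply to monomials in the $\tau_{p,\pi,\iota}$, with $\pi$ in place of $\pi_i(a)$. The substitution \eqref{substitution} preserves $f_k$, $\kappa_k^0$ and $\kappa_k$.

We put
$$\nu(\mm)=\sum_{k\in J_i^-}u_k\kappa_k^0(\mm),\qquad v(\mm)=\sum_{k\in J_i^-}u_k\kappa_k(\mm)\le\nu(\mm).$$
The valuation $v(P)$ of $P\ne0$ is the least $v(\mm)$ over the monomials of $P$. Let $V_v\subset\PP$ be spanned by the monomials with $v(\mm)\ge v$. Like every span of a Galois-stable set of monomials, it is a rational subspace. If $P\in V_v$, $x\in2\BB_i$, $x'\in\C^n$ and $\|x-x'\|\le e^{-2u_i}$, then a term-by-term estimate gives
\begin{equation}\label{trivial}
|P(x)|\le H(P)e^{-v+O(\Lambda_i)},\qquad |P(x)-P(x')|\le H(P)\,\|x-x'\|\,e^{-v+2u_i+O(\Lambda_i)}.
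\end{equation}

The group $\prod_{k\in J_i}\mathrm{GL}_{2F}$ acts on linear forms through the factors $\R^{2F}$, and hence on $\PP$. We call \emph{model coordinates} those obtained when every $s_k$ is replaced by the identity. With $s=(s_k)_{k\in J_i}$, the expansion of $P$ in the $y_{a,\iota}$ is the expansion of $s^{-1}P$ in model coordinates. There are only finitely many sets of model monomials, so constants attached to their spans are uniform in $i$.

Acting on the $k$-th factor, $A_k$ multiplies a model monomial $\mm$ by $\exp(\delta_k(2f_k(\mm)-\deg\mm))$. The matrix $U(Y)$ sends $\mm$ to a combination of monomials in which some indices $c_k>F$ have been replaced by indices $c_k\le F$, and this lowers neither $f_k$ nor $\kappa_k$. No matrix acting on the $k$-th factor changes $f_{k'}$ or $\kappa_{k'}$ for $k'\ne k$.

For a rational subspace $W\subset\PP$, we put $\Delta(W)=e^{-b_i\dim W}\covol(W\cap\PP_\Z)$.

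\begin{lem}\label{count}
For large $i$, every $v\ge0$ and every rational subspace $W\subset V_v$, we have
$$\Delta(W\cap V_{v+u_i})\le e^{u_i/2}\Delta(W).$$
\end{lem}

\begin{proof}
The ratio of the covolumes of $W$ and $W\cap V_{v+u_i}$ is at least the covolume of the image of $W\cap\PP_\Z$ in $V_v/V_{v+u_i}$, for the quotient norm. Let $V_v^0$ be the model version of $V_v$. Then $V_v=s^-V_v^0$, where $s^-=(s_k)_{k\in J_i^-}$ preserves $\PP_\Z$. Write $s^-=gAU$ as in Lemma~\ref{matrices}. The factor $g$ changes covolumes by $e^{o(\delta_i)}$. The factors $A$ and $U$ act on $V_v^0/V^0_{v+u_i}$, where $U^{\pm1}$ is bounded and subgroups of the integer lattice have covolume $\gg1$. Finally, $e^{-b_i}A$ shrinks volumes at most by the product of its eigenvalues below $1$, up to a constant. Hence
$$\log\frac{\Delta(W\cap V_{v+u_i})}{\Delta(W)}\le\Sigma+o(\delta_i),\qquad
\Sigma=\sum_{v\le v(\mm)<v+u_i}\Big(b_i+\sum_{k\in J_i^-}\delta_k(d-2f_k(\mm))_+\Big).$$

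Each term of $\Sigma$ is at most $3d\delta_i$. At most $N/d$ monomials fail to be products of $d$ distinct variables. The sum over the others is at most $N$ times the corresponding expectation over products of $d$ independent uniformly chosen variables. For such a product, the $f_k$ are independent binomial variables with parameters $(d,1/2)$. The probability that some factor has $\pi_i(a)\ne J_i^-$ is $O(Q/r)\le1/d$. The probability that two factors share an index $\sigma_k$ with $k\in J_i^-$ is at most $(\ell+1)d^2/(2m)\le1/d$. Outside these events, $v(\mm)$ equals
$$\Theta=\sum_{k\in J_i^-}u_k(f_k-h)_+.$$
Given all the $(f_k-h)_+$, the conditional expectation of $(d-2f_k)_+$ is at most $\sqrt d$. Therefore
$$\Sigma\le9N\delta_i+3N\sqrt d\,\delta_i\Pr(v\le\Theta<v+u_i).$$

Each value of $f_k$ has probability at most $d^{-1/2}$, and $p_0=\Pr(f_k\le h)\le(1+d^{-1/2})/2$. If $i-j$ is the largest $k\in J_i^-$ with $f_k>h$, then, once the earlier $f_k$ are given, at most $\gamma^j+1$ values of $f_{i-j}$ put $\Theta$ in the interval. Thus
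$$\Pr(v\le\Theta<v+u_i)\le p_0^{\ell+1}+d^{-1/2}\sum_{j=0}^{\ell}p_0^j(\gamma^j+1).$$
For $j\le\ell+1$, the number $(p_0\gamma)^j$ is bounded by an absolute constant, and $\gamma^\ell\ge d$. We conclude that
\begin{equation}\label{Sigma}
\Sigma\le C_0\ell N\delta_i
\end{equation}
with $C_0$ absolute. Only the ratios of the $u_k$ were used, so there is no circularity in the definition of $u_k$. Hence $\Sigma\le u_i/3$, and the lemma follows.
\end{proof}

The valuation involves only the indices of $J_i^-$. The next lemma shows that the further constraints placed on $D_i(t)$ do not annihilate the leading part of a polynomial of small height. For $d'\le d$ and $\kappa=(\kappa_k)_{k\in J_i^-}\in\{0,\ldots,d\}^{J_i^-}$, let $P_{d',\kappa}$ be the sum of the terms of $P$ of degree $d'$ such that $\kappa_k(\mm)\le\kappa_k$ for all $k\in J_i^-$.

\begin{lem}\label{nonvanishing}
For almost every sequence $(Y_k)$, the following holds for all large $i$. If $P\in\PP_\Z$, $H(P)\le e^{2b_i}$ and $P_{d',\kappa}\ne0$, then the polynomial in $\tau$ obtained from $P_{d',\kappa}$ by \eqref{substitution} contains a monomial with $f_k\le h$ for all $k\in J_i^+$.
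\end{lem}

\begin{proof}
Fix $i,d',\kappa$ and work in model coordinates. Let $M$ be the quotient of the space of forms of degree $d'$ by the span of the monomials with $\kappa_k(\mm)>\kappa_k$ for some $k\in J_i^-$. The other monomials form a basis of $M$. We give $M$ the quotient norm and the lattice $M_\Z$ which is the image of the integer forms. The matrices $A=(A_k)_{k\in J_i}$ and $U(Y)=(U(Y_k))_{k\in J_i}$ act on $M$, and so does the whole factor $\mathrm{SL}_{2F}$ for $k\in J_i^+$.

Let $I\subset M$ be spanned by the basis monomials with $f_k>h$ for some $k\in J_i^+$. For $\phi\in M$, let $\phi'$ be the form obtained by deleting these monomials from its expansion in the basis. Let $I_z\supset I$ be the rational subspace of those $\phi$ for which \eqref{substitution} turns $\phi'$ into zero. We first show that
\begin{equation}\label{far}
\dist(\phi,I)\gg\exp(2^Lr\delta_i)\qquad\text{for }\phi\in(I_z\cap M_\Z)\setminus I.
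\end{equation}
In standard coordinates, $\phi'$ is a non-zero rational form with bounded denominator and height $\ll\dist(\phi,I)$, and \eqref{substitution} reads $x_a=\sum_pz_{p,a}\tau_{p,\pi_i(a)}$. As $z$ and $\tau$ vary, this yields every vector with at most $d$ non-zero coordinates, and $\phi'$ cannot vanish at all of these. Hence the coefficient of some monomial in $\tau$ is a non-zero polynomial in $z$. It vanishes at $z_i$, and Lemma~\ref{bases}(ii) gives \eqref{far}.

Let $W\subset I_z$ be a rational subspace of dimension $\rho\ge1$, and let $w$ be the exterior product of a basis of $W\cap M_\Z$. We claim that
\begin{equation}\label{claim}
\sup_Y\|AU(Y)w\|\gg e^{5b_i\rho}.
\end{equation}
Put $\eta=1/(2\ell+2)$. We distinguish two cases.

\bigskip

\textbullet\ \underline{First case: $\dim W/(W\cap I)\ge\eta2^{-L}\rho$.} By \eqref{far} and Minkowski's theorem applied to the projection of $W\cap M_\Z$ orthogonally to $W\cap I$, we have $\|w\|\gg e^{\eta r\delta_i\rho}$. For $k\in J_i^+$, we choose the $Y_k$ one after the other by Lemma~\ref{matrices}(i), losing only a constant. For $k\in J_i^-$ we take $Y_k=0$, losing a factor $\ll e^{2d\delta_i\rho}$. Since $r$ is large, \eqref{claim} follows.

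\bigskip

\textbullet\ \underline{Second case: $\dim W/(W\cap I)<\eta2^{-L}\rho$.} Then $I\ne0$, so $d'>d/2$. Let $e^\chi$ be the largest eigenvalue of $A$ on $\bigwedge^\rho M$ for which some $U(Y)w$ has a non-zero component. The grading by $f=(f_k)_{k\in J_i}$ is rational, so the graded components of $U(Y)w$ are polynomials in $Y$ whose coefficients are rational with bounded denominators. The left side of \eqref{claim} is therefore $\gg e^\chi$.

Consider the connected solvable complex group generated, in each factor, by the $U(Y)$ and the matrices $\mathrm{diag}(xI_F,x^{-1}I_F)$. It preserves $I$. By Borel's fixed point theorem, the closure of the orbit of $W\otimes\C$ in the Grassmannian contains a fixed subspace $W'$. This subspace is graded, say $W'=\bigoplus_fW'_f$. By continuity, $\dim(W'\cap I)\ge\dim(W\cap I)$, and $A$ acts on $\bigwedge^\rho W'$ by a scalar at most $e^\chi$. Let $f$ be a random vector with law $\dim W'_f/\rho$, and put $X_k=2f_k-d'$. Then
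\begin{equation}\label{weights}
\chi/\rho\ge\sum_{k\in J_i}\delta_k\,\E X_k,\qquad \Pr(X_k\le0\text{ for all }k\in J_i^+)<\eta2^{-L}.
\end{equation}

We now prove a normalized matching inequality for this law. Fix $k$ and the other coordinates of $f$, and write $W'_j$ for the piece with $f_k=j$. For $c\le F<c'$, let $T_{cc'}$ be the derivation sending $\mathbf e_{c'}$ to $\mathbf e_c$ in the $k$-th factor. It maps $W'_j$ into $W'_{j+1}$. Suppose that $k\in J_i^+$, or that $j<h$. By \eqref{kappa}, $T_{cc'}$ then takes basis monomials with $f_k=j$ to multiples of basis monomials or sums of such, so we may compute with forms instead of their classes in $M$.

View forms as symmetric tensors of order $d'$, and declare the model variables orthonormal. On tensors with $f_k=j$, the operator $\sum T_{cc'}^*T_{cc'}$ is the scalar $F(d'-j)$, plus one term for each ordered pair of distinct positions. Each such term exchanges two indices or gives zero, so it has norm at most $1$. Likewise, $\sum T_{cc'}T_{cc'}^*$ is within $d^2$ of $F(j+1)$ on tensors with $f_k=j+1$. Computing in both ways the sum of the squared Hilbert--Schmidt norms of the maps $T_{cc'}:W'_j\to W'_{j+1}$, we find
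$$(F(d'-j)-d^2)\dim W'_j\le(F(j+1)+d^2)\dim W'_{j+1}.$$
Up to a factor $1+O(1/F)$, the function $j\mapsto\dim W'_j/\binom{d'}{j}$ is thus non-decreasing, on $[0,d']$ if $k\in J_i^+$ and on $[0,h]$ if $k\in J_i^-$.

Let $X$ be a sum of $d'$ independent uniform signs, and let $\mu=\E|X|$. H\"older's inequality gives $\mu\ge\sqrt{d'/3}\ge\sqrt{d/6}$. For a non-decreasing function $\varphi\ge0$, Chebyshev's correlation inequality gives
$$\E[X\varphi(X)]\ge\mu\,\E[\sgn(X)\varphi(X)]\ge0,\qquad
\E[X\varphi(X)1_{X\le0}]\ge-\mu\,\E[\varphi(X)1_{X\le0}].$$
For the first inequality, apply it to $|X|$ and $\varphi(|X|)-\varphi(-|X|)$. For the second, condition on $X\le0$; monotonicity is then needed only on that half-line.

We apply these inequalities to $X_k$, conditionally on the other coordinates. For $k\in J_i^-$, the second one gives $\E X_k\ge-\mu-O(1/F)$. For $k\in J_i^+$, let $p_k$ be the probability that $X_{i+1},\ldots,X_k$ are all $\le0$, and let $p_i=1$. The first inequality, used on the event defining $p_{k-1}$ and on its complement, gives
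$$\E X_k\ge\mu\,(p_{k-1}-2p_k)_+-O(1/F).$$
Now $\delta_k\ge2^{k-i-1}\delta_{i+1}$ for $k\in J_i^+$, and by \eqref{weights},
$$\sum_{k\in J_i^+}2^{k-i-1}(p_{k-1}-2p_k)=1-2^Lp_{i+L}\ge1-\eta.$$
On the other hand, $\sum_{k\le i}\delta_k\le\delta_{i+1}/(\gamma-1)=(1-2\eta)\delta_{i+1}$. Since $\ell\ge5$, we obtain
$$\chi/\rho\ge\eta\mu\delta_{i+1}-O(\delta_{i+L}/F)\ge\frac{\sqrt d}{3\ell}\,\delta_i-O(\delta_{i+L}/F)\ge5b_i.$$
This proves \eqref{claim} in the second case.

\bigskip

Apply Lemma~\ref{KM} to $e^{-4b_i}AU(Y)$ on $I_z\cap M_\Z$, with $W_*=0$ and $\varepsilon=e^{-b_i}$. By Borel--Cantelli, almost surely, for all large $i$ and all $d',\kappa$, every non-zero $\phi\in I_z\cap M_\Z$ satisfies $\|AU(Y)\phi\|\ge e^{3b_i}$. If $P$ contradicted the lemma, the part of degree $d'$ of $s^{-1}P$ would define such a $\phi$. But $AU(Y)s^{-1}=(g_k^{-1})_{k\in J_i}$, so that $\|AU(Y)\phi\|\le e^{2b_i+o(\delta_i)}$. This is impossible.
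\end{proof}

From now on, $(Y_k)$ is a fixed sequence satisfying Lemmas~\ref{matrices} and~\ref{nonvanishing}.

\begin{lem}\label{size}
Let $i$ be large, $x^0\in\BB_i$, and $P\in\PP_\Z\setminus\{0\}$ with $H(P)\le e^{2b_i}$. Then
$$\sup_t|P(x^0+D_i(t))|\ge e^{-v(P)-u_i/4}.$$
\end{lem}

\begin{proof}
Among the monomials of $P$ of valuation $v(P)$, choose one of maximal degree $d'$, and let $\kappa$ be its vector $(\kappa_k)_{k\in J_i^-}$. By minimality of $v(P)$, all monomials of $P_{d',\kappa}$ have this same vector. After the substitution \eqref{substitution}, $P_{d',\kappa}$ is still defined over $\Q$, so its set of monomials is Galois-stable. By Lemma~\ref{nonvanishing} and \eqref{kappa}, this set contains a monomial $\nn$ with
$$\kappa_k^0(\nn)=\kappa_k\quad(k\in J_i^-),\qquad \kappa^0_k(\nn)=0\quad(k\in J_i^+).$$
The coefficient of $\nn$ is a non-zero element of $\K$ with bounded denominator, and its conjugates are at most $e^{O(\delta_{i+L})}$ in absolute value. Taking the norm, we see that its absolute value is at least $e^{-\Lambda_i}$.

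Now expand $P(x^0+D_i(t))$ in the variables $\tau$. Any further contribution to the coefficient of $\nn$ comes from a monomial $\mm'\mm''$ of $P$ of degree larger than $d'$, where $\mm'$ produces $\nn$ and $\mm''$ is evaluated at $x^0$. Here $\nu(\mm')=v(P)$, while $\nu(\mm'\mm'')\ge v(\mm'\mm'')>v(P)$ by the choice of $d'$. Thus $\nu(\mm'')$ is positive, and hence at least $u_{i-\ell}$. These contributions total at most $e^{-u_{i-\ell}+O(\Lambda_i)}\le e^{-\Lambda_i}/2$.

By \eqref{tau}, the polynomial $P(x^0+D_i(t))$ in $t$ therefore has a coefficient of absolute value at least $e^{-v(P)-2du_{i-\ell}-\Lambda_i}/2$. We conclude with $2du_{i-\ell}\le u_i/5$.
\end{proof}

\section{Upper bound on the exponent}\label{upper}

We first turn the bound of Lemma~\ref{size} into one that holds for most $t$ and for all polynomials at once.

\begin{lem}\label{most}
Let $i$ be large and $x^0\in\BB_i$. Outside a set of $t$ of measure $\ll e^{-c_3b_i}$, where $c_3=c_3(n,d)>0$, every $P\in\PP_\Z\setminus\{0\}$ with $H(P)\le e^{b_i/2}$ satisfies
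$$|P(x^0+D_i(t))|\ge e^{-v(P)-u_i}.$$
\end{lem}

\begin{proof}
The valuation takes at most $(d+1)^{\ell+1}$ values, so we may fix $v(P)=v_0$. Put $y=v_0+u_i$ and
$$\Phi_tP=e^{-b_i}\big(P,\ e^yP(x^0+D_i(t))\big)\in\PP\times\R.$$
In the notation of Lemma~\ref{KM},
$$\VV(W)=\Delta(W)\big(1+e^{2y}\mathcal E(W)^2\big)^{1/2},\qquad
\mathcal E(W)=\sup_t\ \sup_{P\in W,\ H(P)\le1}|P(x^0+D_i(t))|.$$
Let $W_*$ minimize $\VV$. We show that it contains no polynomial of valuation $v_0$. Otherwise, let $v\le v_0$ be the least valuation occurring in $W_*$. The last successive minimum of $W_*\cap\PP_\Z$ is at most $e^{2b_i}$. Indeed, if it were larger, then by Minkowski's second theorem the vectors realizing the other minima would span a subspace with smaller $\VV$. So $W_*$ is spanned by integer polynomials of height at most $e^{2b_i}$, and one of them has valuation $v$. Lemma~\ref{size} gives
$$\VV(W_*)\ge\Delta(W_*)\,e^{y-v-u_i/4-2b_i}.$$
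Since $y-v-u_i\ge0$, Lemma~\ref{count} and \eqref{trivial} give
$$\VV(W_*\cap V_{v+u_i})\le\Delta(W_*)\,e^{u_i/2}\,e^{y-v-u_i+O(\Lambda_i)}<\VV(W_*),$$
a contradiction.

By Lemma~\ref{KM}, outside a set of the stated measure, $\|\Phi_tP\|\ge2e^{-b_i/2}$ for all $P\in\PP_\Z$ of valuation $v_0$. When $H(P)\le e^{b_i/2}$, this forces $|P(x^0+D_i(t))|\ge e^{-y}$.
\end{proof}

We can now prove the upper bound in Theorem~\ref{main}. Choose the $t_i$ independently and uniformly. The point $x_i^0$ of Lemma~\ref{box} does not depend on $t_i$. By Fubini's theorem and Borel--Cantelli, we may fix the $t_i$ so that, for all large $i$, the conclusion of Lemma~\ref{most} holds at $x_i=x_i^0+D_i(t_i)$.

Let $P\in\PP_\Z$ have large height, and choose $i$ with $b_{i-1}/4<\log H(P)\le b_i/4$. Put
$$\alpha_i=\sum_{j<i-Q}\xi_j,\qquad P^*(x)=q_{i-Q}^d\,P(\alpha_i+B_ix).$$
Then $P^*\in\PP_\Z\setminus\{0\}$. We have $\log q_{i-Q}=O(N\gamma^{L-Q}\delta_i)$ and $\log\|B_i\|\le\delta_i/r$, so \eqref{parameters} gives $H(P^*)\le e^{b_i/2}$. Hence $|P^*(x_i)|\ge e^{-v(P^*)-u_i}$.

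Suppose that $P$ has a complex zero within $e^{-4u_i}$ of $\alpha$. By \eqref{rounding}, $P^*$ then has one within $e^{-4u_i+O(\Lambda_i)}$ of $x_i$. Now \eqref{trivial} gives $|P^*(x_i)|\le e^{-v(P^*)-2u_i+O(\Lambda_i)}$, which is a contradiction. Every complex zero of $P$ is therefore at distance at least $e^{-4u_i}\ge H(P)^{-w}$ from $\alpha$, where
$$w=\frac{16\gamma u_i}{b_i}=960\,\gamma\,C_0\,\frac{N\ell^2}{\sqrt d}.$$
Applied to large multiples of a given polynomial, this also shows that $\alpha\in\II(n,d)$. Since $\ell\le8\log d$, the upper bound is proved.

\section{Lower bound on the exponent}\label{lower}

We now assume only that $d\ge2$ and $n\ge d^2$, and we discard the notation of Sections~\ref{construction} to~\ref{upper}. Let $\alpha\in\II(n,d)$ and $w>\omega_d(\alpha)$. Approximation by hyperplanes shows that $w\ge1$. We have
\begin{equation}\label{hypothesis}
\dist(\alpha,Z(P))\gg H(P)^{-w}\qquad\text{for all }P\in\PP_\Z\setminus\{0\}.
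\end{equation}
In this section implied constants may depend on everything except $P$ and the parameter $T$ below. We put $\varepsilon=10^{-3}$ and $K=600\sqrt d$.

\subsection{Action of signed permutations}

\begin{lem}\label{derivative}
For $P\in\PP_\Z\setminus\{0\}$ and $1\le j\le n$, we have $|\partial_jP(\alpha)|\ll H(P)^w|P(\alpha)|$. Consequently $|P(\alpha)|\gg H(P)^{-dw}$.
\end{lem}

\begin{proof}
We may assume that $\partial_jP\ne0$. By \eqref{hypothesis}, neither $P$ nor $\partial_jP$ vanishes on a segment centred at $\alpha$, parallel to the $j$-th axis and of length $\gg H(P)^{-w}$. Thus $|P|$ is monotone on this segment, and is at most $|P(\alpha)|$ on one half of it. Markov's inequality on that half gives the first assertion. The second follows by differentiating until a non-zero constant is reached.
\end{proof}

Let $\MM\subset\PP_\Z$ be the group of forms of degree $d$ which have degree at most $1$ in each variable. Its rank satisfies
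$$N_1=\binom nd\ge\Big(1-\frac d{n+1}\Big)^dN\ge N/4.$$
The group $G$ of signed permutations of the variables acts on $\MM$.

\begin{lem}\label{involution}
For each $g\in G$ there is a primitive subgroup $\MM_g\subset\MM$, of corank at most $\varepsilon N_1$, such that $|(gP)(\alpha)|\ll H(P)^{Kw}|P(\alpha)|$ for all $P\in\MM_g$.
\end{lem}

\begin{proof}
Suppose first that $g^2=1$. In suitable rational coordinates, $g$ changes the signs of $y_1,\ldots,y_k$ and fixes the other variables. It acts on forms of degree $d$ as $(-1)^X$, where $X=\sum_{j\le k}y_j\partial/\partial y_j$. The eigenvalue of $X$ on a uniformly chosen monomial of degree $d$ has a beta-binomial law, with variance
$$d\cdot\frac kn\Big(1-\frac kn\Big)\frac{n+d}{n+1}\le\frac d2.$$
By Chebyshev's inequality, the sum of the eigenspaces with eigenvalue within $100\sqrt d$ of the mean has codimension at most $N/20000\le\varepsilon N_1/3$. On this rational subspace, interpolation expresses $g$ as a polynomial in $X$ of degree at most $200\sqrt d$. This is a differential operator of order at most $K/3$, and Lemma~\ref{derivative} gives the result with $\varepsilon/3$ and $K/3$.

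Every permutation is a product of two permutations of square $1$, so every $g\in G$ is a product of three elements of square $1$. It suffices to apply the first case three times.
\end{proof}

\subsection{Reduction of the height}

The next lemma is a discrete form of the energy argument behind Marstrand's projection theorem.

\begin{lem}\label{dilates}
Let $U$ be a subset of an interval of $X$ integers, with $|U|\ge X^{3/4}$. There are integers $M\in[X^{1/2},X]$, $q\ge1$, $a$ and $\lambda_1,\ldots,\lambda_6\in[1,M]$, and a set $U'\subset[0,M)\cap\Z$, such that $a+q\cdot U'\subset U$ and
$$|\lambda_1\cdot U'+\cdots+\lambda_6\cdot U'|\gg M^2,$$
with an absolute implied constant.
\end{lem}

\begin{proof}
Choose a progression $\Pi=\{a+qj:0\le j<M\}$ maximizing $|U\cap\Pi|/M^{1/2}$, and let $U'$ be the set of $j\in[0,M)$ with $a+qj\in U$. The progression lies in the given interval, and the maximum is at least $X^{1/4}$. Hence $X^{1/2}\le M\le X$. By maximality, a progression with $M'$ terms contains at most a proportion $(M'/M)^{1/2}$ of $U'$.

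Take $x,x'\in(U')^6$ and $\lambda\in\{1,\ldots,M\}^6$ independently and uniformly. Then $\Pr(x=x')\le M^{-3}$. If $x\ne x'$, write $x-x'=jy$ with $y$ primitive and $1\le j\le M$. For given $x'$ and $j$, the condition $\|y\|_\infty\le k$ confines each coordinate of $x$ to a progression with at most $3\min(k,M/j)$ terms. Therefore
$$\Pr(x\ne x',\ \|y\|_\infty\le k)\ll\sum_{j\ge1}\min(k/M,1/j)^3\ll(k/M)^2.$$
The lattice $y^\perp\cap\Z^6$ has covolume $\|y\|$ and contains five independent vectors of length $\ll M$. So, for given $y$, we have $\Pr(\lambda\cdot y=0)\ll1/(M\|y\|)$. Summing over dyadic $k\le2M$ gives $\Pr(\lambda\cdot x=\lambda\cdot x')\ll M^{-2}$. This bound holds for some fixed $\lambda$, and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

We now introduce a dimension for approximate subgroups of $\MM$, and write $kS$ for a $k$-fold sumset. For sequences $S=(S_T)_{T\ge2}$ and $S'=(S'_T)_{T\ge2}$ of finite subsets of $\MM$, write $S\preceq S'$ if $S_T$ is covered by a bounded number of translates of $S'_T$. Given $t>0$, we call $S$ a \emph{family} if each $S_T$ is symmetric and contains $0$, its elements have height $\ll T^t$, and $2S\preceq S$. Fix a non-principal ultrafilter on the integers $T\ge2$, and take the limit along it:
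$$\dim S=\lim\frac{\log|S_T|}{N_1\log T}\in[0,t].$$

Two families have the least upper bound $S+S'$ and the greatest lower bound $S\wedge S'=2S\cap2S'$ for $\preceq$. The latter holds because the intersection of a translate of $S_T$ with a translate of $S'_T$ lies in a translate of $2S_T\cap2S_T'$. Counting the fibres of the addition map gives
$$|S_T||S'_T|\le|S_T+S'_T|\,|2S_T\cap2S'_T|\le|3S_T||3S'_T|.$$
Thus $\dim$ is monotone for $\preceq$ and satisfies
\begin{equation}\label{modular}
\dim(S+S')+\dim(S\wedge S')=\dim S+\dim S'.
\end{equation}

Let $A(t,v)$ be the sequence of the sets
$$A_T(t,v)=\{P\in\MM:\ \text{all coefficients of $P$ lie in }[-T^t,T^t],\ |P(\alpha)|\le T^{-v}\}.$$
The lattice points of a bounded dilate of a symmetric convex body are covered by a bounded number of translates of the set of lattice points of the body. In particular $A(t,v)$ is a family, and constant factors in its definition do not matter.

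\begin{lem}\label{halving}
If $\dim A(t,v)\ge0.9\,t$, then $\dim A(t/2,\,v-101Kwt)\ge0.45\,t$.
\end{lem}

\begin{proof}
The families $A_j=A(t,v-jKwt)$, for $0\le j\le100$, increase with $j$ and have dimensions in $[0.9t,t]$. Choose $j<100$ with $\dim A_{j+1}\le\dim A_j+\varepsilon t$, and put $A=A_{j+1}$. Let $g\in G$. The image of $A_j$ in $\MM/\MM_g$ has $\ll T^{\varepsilon tN_1}$ elements, so $A'=A_j\cap\MM_g$ has dimension at least $\dim A-2\varepsilon t$. We have $gA'\preceq gA$, and $gA'\preceq A$ by Lemma~\ref{involution}. Hence
\begin{equation}\label{almost}
\dim(A\wedge gA)\ge\dim A-2\varepsilon t\qquad\text{for all }g\in G.
\end{equation}

We next replace $A$ by an invariant family. For subspaces such results are proved in \cite{KP}; we adapt the submodularity argument of Polishchuk and Ryan \cite[Theorem 3.1]{PR}. Consider the bounded $G$-invariant function
$$\Psi(S)=\frac2{|G|}\sum_{g\in G}\dim(S\wedge gA)-\dim S.$$
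Since $(S\wedge gA)+(S'\wedge gA)\preceq(S+S')\wedge gA$, equation \eqref{modular} gives
$$\Psi(S+S')+\Psi(S\wedge S')\ge\Psi(S)+\Psi(S').$$
The function $\sup\Psi-\Psi$ is therefore subadditive under sums. Take $S_0$ with $\Psi(S_0)\ge\sup\Psi-\varepsilon t/|G|$, and let $S=\sum_{g\in G}gS_0$. This family is $G$-invariant, and by \eqref{almost},
$$2\dim(S\wedge A)-\dim S=\Psi(S)\ge\Psi(A)-\varepsilon t\ge\dim A-5\varepsilon t.$$
By \eqref{modular}, this means that $\dim(S+A)-\dim(S\wedge A)\le5\varepsilon t$. In particular,
$$\dim S\ge0.89\,t,\qquad \dim(S+A)\le\dim A+5\varepsilon t.$$

Let $U_T$ be the set of all coefficients of elements of $S_T$, and identify $\MM$ with $\Z^{N_1}$. Then $S_T\subset U_T^{N_1}$. The monomials of $\MM$ are permuted transitively by $G$, and they belong to distinct characters of the group of sign changes. Summing against these characters, we see that $2^nP\in(2^nN_1)S_T$ for every $P\in U_T^{N_1}$. By Ruzsa's covering lemma \cite[Lemma 2.14]{TV}, $S_T$ is covered by at most $|S_T+A_T|/|A_T|$ translates of $2A_T$.

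Put $v'=v-100Kwt$. For all $T$ in a set of the ultrafilter, we thus have $|U_T|\ge T^{0.8t}$, and the values at $\alpha$ of the elements of $U_T^{N_1}$ lie in at most $T^{6\varepsilon tN_1}$ intervals of length $T^{-v'}$. Apply Lemma~\ref{dilates} to $U_T$, with $T^t\le X\ll T^t$. As $a+q\cdot U'\subset U_T$, the same covering property holds for $(U')^{N_1}$. For $U''=\sum_j\lambda_j\cdot U'$, the values of the elements of $(U'')^{N_1}$ then lie in at most $T^{36\varepsilon tN_1}$ intervals of length $6MT^{-v'}\le T^{-v'+2t}$.

The set $(U'')^{N_1}$ has $\gg M^{2N_1}$ elements and lies in $[0,6M^2]^{N_1}$, where $M^2\ge T^t$. Cut this cube into cubes of side $T^{t/2}$. By the box principle, $\gg T^{(1/2-36\varepsilon)tN_1}$ elements lie in one small cube and have their values in one interval. Their differences belong to $A_T(t/2,v'-2t)$. Since $1/2-36\varepsilon>0.45$ and $2\le Kw$, the lemma follows.
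\end{proof}

Put $v_0=N_1/10-1$. The box principle gives $\dim A(1,v_0)\ge1-(1+v_0)/N_1=0.9$. Applying Lemma~\ref{halving} with $t=1,1/2,1/4,\ldots$, we find that $A(2^{-j},v_0-202Kw)$ has positive dimension for every $j$. It therefore contains non-zero polynomials for arbitrarily large $T$, and Lemma~\ref{derivative} yields
$$v_0-202Kw\le2^{-j}dw.$$
Letting $j\to\infty$, we get $N/40\le N_1/10\le203Kw$. Since $K=600\sqrt d$ and $w>\omega_d(\alpha)$ was arbitrary, this proves the lower bound and completes the proof of Theorem~\ref{main}.

\bigskip

MSC: 11J13, 11J82, 11H06

\end{document}
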